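# The two-term Weyl law for link spectral invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_k$ be the homogenized link spectral invariants of the two-sphere. We prove that $k\mu_k$ converges to $-\frac12$ times the Ruelle quasimorphism for every area-preserving $C^1$ diffeomorphism. This answers a question of Cristofaro-Gardiner, Humilière, Mak, Seyfaddini and Smith, who treated a class of autonomous maps. The proof combines a localization of winding numbers with the Bochi–Mañé theorem.

## 1. Introduction

Let $\omega$ be an area form of total area $1$ on $S^2$. Let $G^1$ be the group of $C^1$ diffeomorphisms preserving $\omega$, with the $C^1$ topology. Its smooth elements form the subgroup $G^\infty=\mathrm{Ham}(S^2,\omega)$, which is dense [Z].

Cristofaro-Gardiner, Humilière, Mak, Seyfaddini and Smith [C1] used the Floer homology of $k$-component links to construct homogeneous quasimorphisms $\mu_k:G^\infty\to\mathbb R$. These obey the Weyl law $\mu_k\to0$. For maps compactly supported in an open hemisphere $D$, this says that $f_k=\mu_k-\mu_1$ converges to the Calabi invariant.

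In [C2, Question 1.5] the same authors ask whether every $\psi\in\mathrm{Diff}_c(D,\omega)$ satisfies the *two-term Weyl law*
$$\lim_{k\to\infty}k\mu_k(\psi)=\lim_{k\to\infty}k\big(f_k(\psi)-\mathrm{Cal}(\psi)\big)=\mathrm{Cal}(\psi)-\tfrac12\mathrm{Ru}(\psi).\tag{1}$$
Here $\mathrm{Cal}(\psi)=\int_0^1\!\int H_t\,\omega\,dt$ for a compactly supported generating Hamiltonian $H$. The Ruelle invariant $\mathrm{Ru}(\psi)$ is the integral of the asymptotic rotation speed of tangent vectors, measured in full turns [R, GG]. The question is the analogue, with no genericity assumption, of Hutchings's conjecture on the error term for ECH capacities [H].

**Previous results.** By [C2, Theorem 1.3], $k\mu_k(\phi)$ is bounded for every smooth $\phi$, and (1) holds when $\psi$ is generated by an autonomous Hamiltonian with finitely many critical values. Edtmair [E] proved the corresponding boundedness for admissible links in every genus, for PFH spectral invariants and for ECH capacities, all in the smooth category. To my knowledge, the limit had not been identified beyond the autonomous case.

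**New results.** Section 2 recalls the spherical version of the Ruelle invariant (compare [Py]). It is a continuous homogeneous quasimorphism $\mathcal R:G^1\to\mathbb R$, equal to $\mathrm{Ru}-2\,\mathrm{Cal}$ on $\mathrm{Diff}_c(D,\omega)$. Each $\mu_k$ also extends continuously to $G^1$ (Section 3).

**Theorem A.** *For every $\phi\in G^1$,*
$$\lim_{k\to\infty}k\,\mu_k(\phi)=-\tfrac12\,\mathcal R(\phi).$$
*The convergence is uniform on compact subsets of $G^1$.*

**Corollary B.** *Formula (1) holds for every $\psi\in\mathrm{Diff}_c(D,\omega)$.*

**Corollary C.** *$\mathcal R$ extends to a homogeneous quasimorphism on the group of all area- and orientation-preserving homeomorphisms of $S^2$.*

Hutchings's conjecture for ECH capacities is not addressed here.

**Method.** Le Calvez [L] computes the Calabi invariant of a pseudo-rotation as an average winding number of pairs of points. He measures the windings of a high iterate in a foliation adapted to that iterate. Only pairs meeting a common leaf wind relative to the foliation, and their contribution is bounded with constants independent of its geometry. He then divides by the order of the iterate.

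We share the viewpoint of average windings, and our argument resembles this scheme, with small cells in place of leaves. We write the spectral invariant as a sum of pairwise windings and localize the sum to pairs in a common cell. These pairs now give the main term, which is $\mathcal R$. The error is at most an absolute constant times the Dirichlet energy of the map, in any conformal structure we choose. Finally we adapt that structure to a high iterate. This is possible when the Lyapunov exponents vanish, and the Bochi–Mañé theorem reduces the problem to that case.

**Conventions.** We set $\omega(X_H,\cdot)=dH$ and $\theta=\frac1{2\pi}\arg$. The letter $C$ and the notation $O(\cdot)$ always refer to *absolute* constants. In contrast, the threshold in "for large $k$" may depend on the complex structure and on the compact family of maps under consideration.

## 2. Winding numbers on the sphere

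Fix a smooth complex structure $J$ inducing the orientation of $\omega$. A *coordinate* is a biholomorphism $(S^2,J)\to\mathbb C\cup\{\infty\}$.

Let $W$ be obtained from $S^2\times S^2$ by replacing the diagonal with the circle bundle $P$ of oriented tangent directions. It is a closed disc bundle over $S^2$, so it is compact and simply connected. We regard $v\in P_z$ as a pair $(z,w)$ with $w=z$. Each $\phi\in G^1$ induces a homeomorphism $\hat\phi$ of $W$.

In a coordinate, define the 1-forms
$$\lambda(z)=\int d_z\theta(z-w)\,\omega(w),\qquad \eta=d\theta(z-w)-\lambda(z)-\lambda(w).$$
Then $\lambda$ is smooth on $\mathbb C$ and $d\lambda=\omega$. Affine changes of coordinate preserve each term of $\eta$. The change $z\mapsto1/z$ subtracts $d\theta(z)$ from $\lambda(z)$, and subtracts $d\theta(z)+d\theta(w)$ from $d\theta(z-w)$.

Hence $\eta$ is a well-defined smooth form on $W$, symmetric in $z$ and $w$, with
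$$d\eta=-\omega(z)-\omega(w),\qquad \eta|_P=d\theta(v)-2\lambda.\tag{2}$$

For $\phi\in G^1$, let $\ell_\phi$ be the continuous function on $W$ such that
$$d\ell_\phi=\hat\phi^*\eta-\eta\ \text{ off }P,\qquad \iint\ell_\phi\,\omega\,\omega=0.$$
To see that it exists, note that local primitives are given by
$$\theta\Big(\frac{\phi z-\phi w}{z-w}\Big)-S(z)-S'(w),\tag{3}$$
where $S,S'$ are local primitives of $\phi^*\lambda-\lambda$. They extend continuously to $P$, and they can be glued because $W$ is simply connected.

Formula (3) also shows that $\phi\mapsto\ell_\phi$ is continuous from $G^1$ to $C^0(W)$. By uniqueness, $\ell_\phi$ is symmetric and
$$\ell_{\phi\psi}=\ell_\phi\circ\hat\psi+\ell_\psi.$$

On a fibre $P_z$, the function $\ell_\phi$ is $\theta(D\phi\,v)-\theta(v)$ plus a constant, so its oscillation is at most $\frac12$. Let $r_\phi(z)$ be its average over $P_z$, and put
$$R_J(\phi)=\int r_\phi\,\omega,\qquad \mathcal R(\phi)=\lim_{p\to\infty}R_J(\phi^p)/p.$$
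Then $R_J$ is a continuous quasimorphism of defect at most $\frac12$. So $\mathcal R$ is a homogeneous quasimorphism, it is continuous as a uniform limit, and
$$|\mathcal R-R_J|\le\tfrac12.\tag{4}$$

By (2), changing $J$ changes $\eta$ by $dF$ for a smooth symmetric function $F$ on $W$. It therefore changes $\ell_\phi$ by $F\circ\hat\phi-F$, so **$\mathcal R$ does not depend on $J$**. On each fibre of $P$, the function $F$ is the difference of the angle functions of two linear complex structures, so its oscillation there is at most $\frac12$.

The next lemma is a spherical form of Fathi's formula relating action and winding; see [GG, S].

**Lemma 1.** *Let $H$ be a smooth mean-zero Hamiltonian with flow $\phi^t$, and let $\phi=\phi^1$. Then, on $W$,*
$$\ell_\phi(z,w)=\int_{t\mapsto\hat\phi^t(z,w)}\eta\;-\int_0^1\big(H_t(\phi^tz)+H_t(\phi^tw)\big)\,dt.\tag{5}$$
*Moreover, for every $z$,*
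$$\int\ell_\phi(z,w)\,\omega(w)=0.\tag{6}$$

*Proof.* By (2) and Cartan's formula, the right side of (5) has differential $\hat\phi^*\eta-\eta$. It remains to prove (6) for that right side. Since $\phi^t$ preserves area, it suffices to show, for a fixed mean-zero $H$ and $X=X_H$, that
$$\int\eta_{(z,w)}\big(X(z),X(w)\big)\,\omega(w)=H(z).$$

The term $\eta(X(z),0)$ integrates to zero by the definition of $\lambda$. For the other term, let $\beta$ be the restriction of $\eta$ to the disc fibre $W_z$. We have $d\beta=-\omega$ and $\int_{\partial W_z}\beta=-1$. Therefore
$$\int\beta(X)\,\omega=\int\beta\wedge dH=-\int_{\partial W_z}H\beta+\int H\,d\beta=H(z).\qquad\square$$

Suppose $\psi$ is generated by a Hamiltonian $H$ compactly supported in $D$. Choose $\infty\notin\overline D$, apply (5) to $H_t-\int H_t\omega$, and average over $P$. Stokes' theorem gives $\int\lambda(X_{H_t})\,\omega=\int H_t\,\omega$. Using (2) and homogenizing, we obtain
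$$\mathcal R(\psi)=\mathrm{Ru}(\psi)-2\,\mathrm{Cal}(\psi).\tag{7}$$

## 3. The spectral invariant as a sum of windings

A *monotone link* $L=L_1\cup\dots\cup L_k$ is a union of disjoint smooth circles whose complementary components all have area $1/(k+1)$. We use the following facts about its spectral invariant $c_L$.

**(F1)** [C1, Theorem 1.13]. The invariant $c_L$ is subadditive under composition of Hamiltonians. For mean-zero $H$, one defines $\mu_k(\phi_H^1)=\lim_p c_L(H^{\#p})/p$. In particular,
$$\mu_k(\phi^1_H)\le c_L(H).$$

**(F2)** [C1, Theorems 7.6 and 7.7; C2, §2.2]. The function $\mu_k$ is independent of $L$ and is Hofer-Lipschitz. It is a homogeneous quasimorphism of defect at most $2/k$.

**(F3)** [C1, §7.2]. The torus $\Lambda=\mathrm{Sym}(L)$ is a monotone Lagrangian in $\mathrm{Sym}^k(S^2)\cong\mathbb{CP}^k$. The number $kc_L(H)$ is the Lagrangian spectral invariant, in the sense of [LZ], of the unit $[\Lambda]\in QH_k(\Lambda)$ for the Hamiltonian $\sum_iH_t(z_i)$. The symplectic form is induced by $\sum_i\omega(z_i)$. The form and the Hamiltonian are smoothed in a sufficiently small neighbourhood of the diagonal, which changes neither the chords from $\Lambda$ nor their actions.

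A smooth symplectic map that is $C^1$-close to the identity has small Hofer norm, as one sees in a Weinstein chart. Thus sequences in $G^\infty$ that converge in $G^1$ are Hofer-Cauchy. By (F2), $\mu_k$ extends continuously to $G^1$.

**Lemma 2.** *Let $L$ be an oriented monotone link. Let $H$ have mean zero, and suppose that $\phi=\phi_H^1$ satisfies $\phi(L)\pitchfork L$. Then there are points $z_i,y_i\in L_i$, with $\{\phi z_1,\dots,\phi z_k\}=\{y_1,\dots,y_k\}$, that have the following property.*

*Let $v_i$ be the direction of $L_i$ at $z_i$. Let $\gamma_i$ be any path in $L_i$ from $y_i$ to $z_i$, and let $\hat\gamma_i$ be its lift to $P$ by the directions of $L_i$. Then, for every $J$,*
$$kc_L(H)=-\frac{\Sigma_1+\Sigma_2}{k+1}+O(1),$$
*where*
$$\Sigma_1=\sum_{i<j}\ell_\phi(z_i,z_j)+\sum_i\ell_\phi(v_i),\qquad \Sigma_2=\sum_{i<j}\int_{(\gamma_i,\gamma_j)}\eta+\sum_i\int_{\hat\gamma_i}\eta.$$

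*Proof.* First let $J$ be the complex structure used to form the symmetric product.

By monotonicity, the Floer generators of degree $k$ have only finitely many actions. So (F3) shows that $kc_L(H)$ is the action of one of them. Such a generator consists of a chord $t\mapsto\{\phi^tz_i\}$, with $z_i,y_i$ as in the statement, and a capping $u$. Orient $u$ so that its boundary follows the chord forwards and returns inside $\Lambda$. The action is then
$$A(u)=\sum_i\int_0^1H_t(\phi^tz_i)\,dt+\mathrm{area}(u).$$

Trivialize the complex tangent bundle over $u$. Along the chord, consider the Lagrangian planes obtained from $T\Lambda$ by the linearized flow. Along the return path, consider $T\Lambda$. Let $\kappa(u)$ be the net change of $\theta(\det)$ along these two paths of planes.

Up to the conventional sign and shift, the degree is the Maslov index of the loop obtained by closing these paths with a short path between transverse planes. The short path contributes at most $k$, and the shift is $O(k)$. As the degree is $k$, we get $\kappa(u)=O(k)$.

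A line in $\mathbb{CP}^k$ has area $1$ and Chern number $k+1$. By monotonicity, $A-\kappa/(k+1)$ is therefore independent of the capping. So for *every* capping $u'$ of this chord,
$$kc_L(H)=A(u')-\frac{\kappa(u')}{k+1}+O(1).\tag{8}$$

Choose $\infty$ off $L$ and off the $k$ trajectories. Take $u'$ inside $\mathrm{Sym}^k\mathbb C\cong\mathbb C^k$, with return path $\{\gamma_i\}$. Its area is the integral of $\sum_i\lambda(x_i)$ around its boundary, where $x_1,\dots,x_k$ denote the moving points.

The elementary symmetric functions are coordinates on $\mathrm{Sym}^k\mathbb C$, with Jacobian $\pm\prod_{i<j}(x_i-x_j)$. Hence $\kappa(u')$ is the integral of
$$\sum_{i<j}d\theta(x_i-x_j)+\sum_id\theta(\xi_i),$$
where $\xi_i$ is the moving tangent direction at $x_i$.

Since $(k-1)+2=k+1$, we have
$$\sum_{i<j}d\theta(x_i-x_j)+\sum_id\theta(\xi_i)-(k+1)\sum_i\lambda(x_i)=\sum_{i<j}\eta(x_i,x_j)+\sum_i\eta(\xi_i),$$
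and similarly
$$(k+1)\sum_iH_t(x_i)=\sum_{i<j}\big(H_t(x_i)+H_t(x_j)\big)+\sum_i2H_t(x_i).$$
Substituting these identities in (8) and using (5) proves the formula for this $J$.

Now change $J$, so that $\eta$ changes by $dF$. The changes in the two sums over $i<j$ cancel, because $\{\phi z_i\}=\{y_i\}$ and $F$ is symmetric. The remaining change is a sum of $k$ differences of values of $F$ within a fibre of $P$. Its absolute value is at most $k/2$. $\square$

## 4. Cancellation between different cells

Fix $J$. Let $g$ be the conformal metric with area form $\omega$, and let $g_0$ be a conformal round metric of curvature $1$. Convexity, round discs, and gnomonic and stereographic charts refer to $g_0$. Gnomonic charts preserve convexity, and stereographic charts are coordinates. Put
$$E_J(\psi)=\int\|D\psi\|_g^2\,\omega,$$
using the operator norm. Since $\psi$ preserves area,
$$E_J(\psi)=E_J(\psi^{-1})\ge1=E_J(\mathrm{id}).$$

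**Lemma 3.** *For large $k$ there are disjoint open convex cells $T_1,\dots,T_k$ with $\omega(T_i)=1/k$ and $\mathrm{diam}_g\,T_i\le Ck^{-1/2}$.*

*Proof.* Call a region *good* if its $\omega$-area lies in $\frac1k\mathbb Z$. Cut the sphere into four congruent lunes, and each lune into two octants. Cut each octant into three quadrilaterals by joining its centre to the midpoints of its sides. By the intermediate value theorem, we can move the successive geodesic cuts by $o(1)$ so that all the pieces are good.

Each of the 24 convex quadrilaterals is the image of the unit square under a projective map. These maps send segments to geodesic arcs and are $C$-bi-Lipschitz for $g_0$. There is an integer $M$, depending on $J$, such that the pulled-back densities of $\omega$ vary by a factor of at most $2$ on sets of diameter $2/M$.

Cut each square into $M$ columns, and each column into $M$ rectangles. Adjust the cuts again, so that the rectangles are good and tend to squares of side $1/M$.

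Such a rectangle has area $n/k$ for a large integer $n$. Put $s=\lfloor\sqrt n\rfloor$. Cut the rectangle into $s$ columns of area $\lfloor n/s\rfloor/k$ or $\lceil n/s\rceil/k$, and cut each column into rectangles of area $1/k$. Both sides of these last rectangles are comparable to $1/(M\sqrt n)$, with absolute constants.

Their images $T_i$ are convex and satisfy $(\mathrm{diam}_{g_0}T_i)^2\le C\,\mathrm{area}_{g_0}T_i$. For large $k$ the ratio $g/g_0$ is nearly constant on each cell, which gives the same inequality for $g$. $\square$

Let $U,V\subset S^2$ be disjoint simply connected domains. For $z,z'\in U$ and $w,w'\in V$, define
$$\chi(z,z';w,w')=\theta\left(\frac{(z-w)(z'-w')}{(z-w')(z'-w)}\right),$$
taking the continuous branch that vanishes when $z=z'$. It is independent of the coordinate and symmetric in the two pairs.

The next lemma is a variant of the classical area theorem for non-overlapping domains (Grunsky, Lebedev).

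**Lemma 4.** *Let $B_1,\dots,B_k$ be open round discs smaller than hemispheres. Let $z_i,z_i'$ lie in the concentric disc $\frac12B_i$ of half the radius. Let $N$ be the number of ordered pairs $(i,j)$, including those with $i=j$, such that $B_i\cap B_j\ne\emptyset$. Then*
$$\Big|\sum_{B_i\cap B_j=\emptyset}\chi(z_i,z_i';z_j,z_j')\Big|\le CN.$$

*Proof.* Outside $B_i$, let $u_i$ be a branch of $\log\frac{z-z_i}{z-z_i'}$. Up to an additive constant, it does not depend on the coordinate.

Choose a coordinate in which $B_i$ is the unit disc and $|z_i|,|z_i'|\le\frac12$. Extend $u_i$ to a Lipschitz function on the sphere by $u_i(z)=u_i(1/\bar z)$ for $|z|<1$. Then $\bar\partial u_i$ vanishes outside $B_i$. For $|z|>1$ we have $|u_i'(z)|\le4|z|^{-2}$. Since the $L^2$ norm of 1-forms is conformally invariant,
$$\|\bar\partial u_i\|=\|\partial u_i\|\le C.$$

If $B_i\cap B_j=\emptyset$, then Stokes' theorem and the residue theorem give
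$$\int\bar\partial u_j\wedge\partial u_i=-\oint_{\partial B_j}u_i\,du_j=-2\pi\sqrt{-1}\,\big(u_i(z_j)-u_i(z_j')\big).$$
The real part of this is $4\pi^2\chi(z_i,z_i';z_j,z_j')$.

Put $u=\sum_iu_i$. From $\int du\wedge d\bar u=0$ we get $\|\partial u\|=\|\bar\partial u\|$. Hence
$$\Big|\sum_{i,j}\int\bar\partial u_j\wedge\partial u_i\Big|\le\|\bar\partial u\|^2\le\sum_{B_i\cap B_j\neq\emptyset}\|\bar\partial u_i\|\,\|\bar\partial u_j\|\le CN.$$
Removing the $N$ intersecting pairs from the sum on the left changes it by at most $CN$. $\square$

We also need a consequence of uniform differentiability. Let $\mathcal K\subset G^1$ be compact. For $\psi\in\mathcal K$ and $p\in S^2$, let $f$ express $\psi$ from the gnomonic chart centred at $p$ to the stereographic chart centred at $\psi(p)$. There is $\delta>0$, independent of $\psi$ and $p$, such that for $|x|,|y|<\delta$,
$$f(x)-f(y)=Df(0)(x-y+e)\quad\text{with}\quad|e|\le\tfrac12|x-y|.\tag{9}$$
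In particular, the angle between $x-y$ and $x-y+e$ is at most $\pi/6$.

**Lemma 5.** *Let $\mathcal K\subset G^1$ be compact. For large $k$, all $\psi\in\mathcal K$ and all $z_i,z_i'\in T_i$,*
$$\Big|\sum_{i<j}\chi(\psi z_i,\psi z_i';\psi z_j,\psi z_j')\Big|\le Ck\,E_J(\psi).$$
*The branches are those for $U=\psi T_i$ and $V=\psi T_j$.*

*Proof.* Put $K_i=\|D\psi(z_i)\|_g\ge1$. The functions $\|D\psi\|_g$ are uniformly bounded and equicontinuous, and $g/g_0$ is nearly constant at small scales. So for large $k$ there are round discs $B_i$, centred at $\psi z_i$, with
$$\psi T_i\subset\tfrac12B_i,\qquad\mathrm{diam}_gB_i\le CK_ik^{-1/2}.$$

If $B_j$ meets $B_i$, then $z_j$ is at distance $o(1)$ from $z_i$, so $K_j\le2K_i$. Thus $\psi T_j$ lies in the $g$-ball of radius $CK_ik^{-1/2}$ about $\psi z_i$. The sets $\psi T_j$ are disjoint and have area $1/k$, so there are at most $CK_i^2$ such indices $j$. Therefore
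$$N\le C\sum_iK_i^2\le Ck\,E_J(\psi).$$
Lemma 4 now bounds the sum over pairs with disjoint discs.

It remains to show that $|\chi|\le2$ when $i\ne j$ and $B_i$ meets $B_j$. In the gnomonic chart at $z_i$, the cells $T_i,T_j$ are disjoint convex sets within distance $\delta$ of the origin. The differences $x-y$, for $x\in T_i$ and $y\in T_j$, therefore lie in a half-plane.

By (9), the vectors $f(x)-f(y)$ avoid a ray. So a continuous branch of $\theta(f(x)-f(y))$ has oscillation at most $1$. The number $\chi$ is an alternating sum of four values of this branch, so $|\chi|\le2$. $\square$

## 5. The main estimate

Put $\rho_k=k\mu_k+\frac12\mathcal R$.

**Proposition 6.** *Let $\phi_n\in G^\infty$ converge in $G^1$ to $\phi$, and let $k_n\to\infty$. Then, for every $J$,*
$$\limsup_{n\to\infty}|\rho_{k_n}(\phi_n)|\le C\,E_J(\phi).$$

*Proof.* It suffices to bound $\rho_{k_n}(\phi_n)$ from above. Indeed, inversion changes the sign of $\rho_k$ and preserves $E_J$.

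For $k=k_n$, take the cells of Lemma 3. In each $T_i$ choose a smooth convex curve $L_i$ enclosing area $1/(k+1)$. These curves form a monotone link $L$.

Perturb $\phi_n$ so that $\phi_n(L)\pitchfork L$. By continuity of $\mu_k$ and $\mathcal R$, we can do this while keeping $\phi_n\to\phi$ and changing $\rho_{k_n}(\phi_n)$ by $o(1)$. The family $\{\phi_n\}\cup\{\phi,\mathrm{id}\}$ is compact, so Lemma 5 applies to it.

Write $\psi=\phi_n$, $\ell=\ell_\psi$ and $E=E_J(\psi)$, with $n$ large. Apply Lemma 2 to a mean-zero Hamiltonian $H$ generating $\psi$. Choose each $\gamma_i$ to be an embedded arc or a constant path. Let $\sigma_i=k\,\omega|_{T_i}$. These are probability measures, and $\sum_i\sigma_i=k\omega$.

**Step 1: the sum $\Sigma_1$.** Let $i\ne j$, $z_i'\in T_i$ and $z_j'\in T_j$. Choose $\infty$ away from these two cells and their images. Then (3) holds on $T_i\times T_j$, and gives
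$$\begin{aligned}&\ell(z_i,z_j)-\ell(z_i,z_j')-\ell(z_i',z_j)+\ell(z_i',z_j')\\&\qquad=\chi(\psi z_i,\psi z_i';\psi z_j,\psi z_j')-\chi(z_i,z_i';z_j,z_j').\end{aligned}$$
Sum over $i<j$. By Lemma 5, the right side sums to $O(kE)$.

Now integrate each $z_i'$ against $\sigma_i$. We write $\ell(z,\sigma_j)$ and $\ell(\sigma_i,\sigma_j)$ for the resulting averages. By (6),
$$\sum_{j\ne i}\ell(z,\sigma_j)=-\ell(z,\sigma_i)\qquad\text{for every }z.$$
So only pairs in a common cell remain:
$$\sum_{i<j}\ell(z_i,z_j)=-\sum_i\ell(z_i,\sigma_i)+\frac12\sum_i\ell(\sigma_i,\sigma_i)+O(kE).\tag{10}$$

The functions $\ell_{\phi_n}$ converge uniformly on $W$, so they are equicontinuous. Pairs in $T_i\times T_i$ are at distance $o(1)$ in $W$ from the fibre $P_{z_i}$. Hence each of $\ell(z_i,\sigma_i)$, $\ell(\sigma_i,\sigma_i)$ and $\ell(v_i)$ is within $1$ of $r_\psi(z_i)$. Also $\frac1k\sum_ir_\psi(z_i)=R_J(\psi)+o(1)$. Thus (10) gives
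$$\Sigma_1=\Big(-1+\frac12+1\Big)\sum_ir_\psi(z_i)+O(kE)=\frac k2R_J(\psi)+O(kE).\tag{11}$$

**Step 2: the sum $\Sigma_2$.** For $w\notin L_i$, put
$$b_i(w)=\int_{\gamma_i\times\{w\}}\eta.$$
By the definition of $\lambda$ and Fubini's theorem, $\int b_i\,\omega=0$.

For $i\ne j$, use a continuous branch of $\theta(z-w)$ on $T_i\times T_j$. The terms involving $\lambda$ cancel, and we find
$$\int_{(\gamma_i,\gamma_j)}\eta-b_i(z_j')-b_j(z_i')=\chi(z_i,z_i';z_j,z_j')-\chi(y_i,z_i';y_j,z_j').$$
Sum over $i<j$, apply Lemma 5 to the identity map, and average as before. This gives
$$\sum_{i<j}\int_{(\gamma_i,\gamma_j)}\eta=-\sum_i\int b_i\,d\sigma_i+O(k).$$

We claim that $b_i(w)=O(1)$ for $w\in T_i\setminus L_i$, and that $\int_{\hat\gamma_i}\eta=O(1)$. Compute both in the stereographic coordinate centred at $z_i$.

In these coordinates $\lambda$ is bounded near the origin by a constant depending only on $J$. The length of $L_i$ tends to zero, so $\int_{\gamma_i}\lambda=o(1)$.

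In the gnomonic chart, $\gamma_i$ is an arc of a convex curve. Its angle seen from $w$ changes by at most one turn, and so does its tangent direction. For the identity map, $Df(0)$ in (9) is conformal. Passing to the stereographic chart therefore alters each of these changes by at most $\frac16$ of a turn. This proves the claim, and hence
$$\Sigma_2=O(k).\tag{12}$$

**Conclusion.** By (F1), Lemma 2, (11) and (12),
$$k\mu_k(\psi)\le kc_L(H)=-\frac{k}{2(k+1)}R_J(\psi)+O(E).$$
The sequence $R_J(\phi_n)$ is bounded, and $E_J(\phi_n)\to E_J(\phi)\ge1$. Together with (4), this proves the upper bound. $\square$

## 6. Removing the error term

Say that $f\in G^1$ has *zero exponents* if $\frac1m\log\|Df^m(z)\|\to0$ as $m\to\pm\infty$, for almost every $z$. Powers of such a map also have zero exponents.

The Bochi–Mañé theorem [B, Theorem A] states that a $C^1$-generic area-preserving diffeomorphism of a closed surface is either Anosov or has zero Lyapunov exponents almost everywhere. The sphere has no continuous line field, so it has no Anosov diffeomorphism. Hence **maps with zero exponents are dense in $G^1$**.

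The next lemma uses the Lyapunov metric of Pesin theory.

**Lemma 7.** *If $f\in G^1$ has zero exponents, then $E_J(f)<2$ for some smooth $J$.*

*Proof.* Since $f$ preserves area, $\|Df\|_g^2$ is the ratio of the larger to the smaller singular value of $Df$. This ratio can be computed in any metric conformal to $g$.

Fix a background metric and let $M=\max\|Df^{\pm1}\|$. Define continuous metrics
$$q^N_z(v)=\sum_{|m|\le N}e^{-|m|/2}\,|Df^m(z)v|^2.$$
Termwise comparison shows that the singular values of $Df$ for $q^N$ lie in $[M^{-1},M]$. Their ratio is thus at most $M^2$, for all $N$.

At almost every point, $q^N$ converges to a positive definite form $q$. Shifting the index gives
$$e^{-1/2}q_z(v)\le q_{f(z)}(Df\,v)\le e^{1/2}q_z(v).$$
So the ratio of singular values converges almost everywhere to a limit that is at most $e^{1/2}<2$.

By dominated convergence, the integral of this ratio is less than $2$ for large $N$. Approximate $q^N$ uniformly by a smooth metric, and let $J$ be its conformal structure. $\square$

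**Proof of Theorem A.** For $\phi\in G^1$, define
$$\rho^*(\phi)=\sup\,\limsup_{n\to\infty}|\rho_{k_n}(\phi_n)|.$$
The supremum is over all sequences $k_n\to\infty$ and all sequences $\phi_n\in G^\infty$ converging to $\phi$. This function has three properties:

1. $\rho^*(\phi)\le C\,E_J(\phi)$ for every $J$.
2. $p\,\rho^*(\phi)\le\rho^*(\phi^p)$ for every integer $p\ge1$.
3. $\rho^*(\phi\psi)\le\rho^*(\phi)+\rho^*(\psi)+C$.

The first is Proposition 6. The second holds because $\rho_k$ is homogeneous and $\phi_n^p\to\phi^p$. For the third, let smooth maps $h_n$ converge to $\phi\psi$, choose smooth $\psi_n\to\psi$, and write $h_n=(h_n\psi_n^{-1})\psi_n$. By (F2), the defects of the $\rho_k$ are bounded by an absolute constant, and the inequality follows.

Fix $\phi\in G^1$, an integer $p\ge1$, and a complex structure $J_0$. Choose $f$ with zero exponents so close to $\phi$ that
$$E_{J_0}(\phi^pf^{-p})<2.$$
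By Lemma 7, there is another complex structure $J$ with $E_J(f^p)<2$. The three properties give
$$p\,\rho^*(\phi)\le\rho^*(\phi^p)\le\rho^*(\phi^pf^{-p})+\rho^*(f^p)+C\le C',$$
where $C'$ is an absolute constant. Letting $p\to\infty$ shows that $\rho^*(\phi)=0$.

Since $\mathcal R$ is continuous, we obtain
$$k_n\mu_{k_n}(\phi_n)\to-\tfrac12\mathcal R(\phi)$$
whenever $k_n\to\infty$ and smooth $\phi_n$ converge to $\phi$. The same holds for $\phi_n\in G^1$: replace each $\phi_n$ by a nearby smooth map, changing $k_n\mu_{k_n}$ by less than $1/n$. Convergence along all such sequences implies uniform convergence on compact sets. $\square$

**Proof of Corollary B.** Let $H$ be compactly supported in $D$ and generate $\psi$. On the equator, its mean-zero normalization equals $-\int H_t\,\omega$. Lagrangian control [C2, §2.2] therefore gives $\mu_1(\psi)=-\mathrm{Cal}(\psi)$. Hence $f_k(\psi)-\mathrm{Cal}(\psi)=\mu_k(\psi)$, and (1) follows from Theorem A and (7). $\square$

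**Proof of Corollary C.** By [C2, §2.2], differences of the $\mu_k$ extend $C^0$-continuously to area- and orientation-preserving homeomorphisms. So
$$s_k=4k(\mu_{2k}-\mu_k)$$
is a homogeneous quasimorphism on that group. Its defect is at most $12$, by (F2). On $G^1$ we have $s_k\to\mathcal R$, by Theorem A.

In the spirit of the extension of the Calabi invariant in [C2], choose a linear functional $\Phi$ on the space of all real sequences that restricts to a Banach limit on bounded sequences. Then $h\mapsto\Phi\big((s_k(h))_k\big)$ is homogeneous, has defect at most $12$, and equals $\mathcal R$ on $G^1$. $\square$
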